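\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathbb M}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\cE}{\mathcal E}
\newcommand{\hv}{\mathsf v}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}

\title[Representations of the DAHA of type $C^\vee C_n$]{Finite dimensional representations of the double affine Hecke algebra of type $C^\vee C_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
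\begin{abstract}
We find the number of finite dimensional irreducible representations in each block of the double affine Hecke algebra (DAHA) of type $C^\vee C_n$. The rank and the four boundary parameters are arbitrary, $q$ is not a root of unity, and $t\ne\pm1$. When $t$ is not a root of unity, the total number is expressed through the basic representation of $D_4^{(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

Cherednik's double affine Hecke algebras (DAHA) \cite{C} underlie the theory of Macdonald polynomials. The one with the most parameters is Sahi's algebra of type $C^\vee C_n$ \cite{Sa}, which depends on $q$, $t$ and four boundary parameters. For $n=1$ and $q$ not a root of unity, Oblomkov and Stoica \cite{OS} found its finite dimensional irreducible representations and labelled them by real roots of $D_4^{(1)}$. Huang \cite{H} later gave a direct proof. The method of \cite{OS} is a reduction to the Deligne--Simpson problem \cite{CB}. That problem is now solved \cite{CH}, but the reduction is special to rank one.

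In higher rank, particular representations have been obtained from the polynomial representation \cite{C,Kas} and by monodromy \cite{EGO}, and the spherical ones are known for DAHA with equal parameters \cite{VV1}. More is known about the rational analogues, the wreath product symplectic reflection algebras. Etingof \cite{E} conjectured a formula for the number of their finite dimensional irreducible representations. It was proved by Shan and Vasserot \cite{SV} in the cyclic case and by Bezrukavnikov and Losev \cite{BL} in general. We know of no such result for the DAHA of type $C^\vee C_n$ with $n>1$.

Here we treat all ranks and all boundary parameters. For $q$ not a root of unity and $t\neq\pm1$, Theorem~\ref{main} decides which blocks contain finite dimensional representations and counts the irreducible ones in each block. For $t$ not a root of unity, Theorem~\ref{total} turns this into a formula in terms of $D_4^{(1)}$. The shape of that formula is borrowed from \cite{E,BL}, but we do not use their results, and we allow the degenerate parameters that make the finite Hecke subalgebras nonsemisimple. We obtain the Grothendieck group and the span of the characters, not the individual irreducible characters. We do not treat the cases where $t=-1$ or $q$ is a root of unity. For $t=1$ the algebra is the wreath product of the rank one DAHA with $S_n$.

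The proof uses a graded model of a block, following Lusztig \cite{L}, Webster \cite{W} and Liu \cite{Liu}; its geometry is close to Kato's exotic nilpotent cone \cite{Kt}. The main step is Proposition~\ref{far}, which gives a criterion for a virtual module to be a combination of finite dimensional ones. Its proof shortens loops in the manner of He and Nie \cite{HN}. The use of a diagram involution to describe characters in type $C$ goes back to Enomoto and Kashiwara \cite{EK}, and the last section is a form of level-rank duality \cite{F}.

\section{The double affine Hecke algebra of rank $n$}

We work over $\CC$ and fix square roots $q^{1/2}$, $t^{1/2}$. From now on $q$ is not a root of unity and $t\ne\pm1$.

\begin{defi}
Let $k_0,k_1,u_0,u_1\in\CC^*$. The algebra $H=H_n$ is generated by elements $T_0,\dots,T_n$ satisfying the braid relations of type $\widetilde C_n$ and by commuting invertible elements $X_1,\dots,X_n$, subject to
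\begin{gather*}
(T_i-t^{1/2})(T_i+t^{-1/2})=0,\qquad T_iX_iT_i=X_{i+1}\qquad(0<i<n),\\
T_iX_j=X_jT_i\qquad(j\ne i,i+1),\\
(T_0-k_0)(T_0+k_0^{-1})=(T_n-k_1)(T_n+k_1^{-1})=0,\\
(T_0^\vee-u_0)(T_0^\vee+u_0^{-1})=(T_n^\vee-u_1)(T_n^\vee+u_1^{-1})=0,
\end{gather*}
where $T_0^\vee=q^{-1/2}T_0^{-1}X_1$ and $T_n^\vee=X_n^{-1}T_n^{-1}$.
\end{defi}

For $n=1$ this is the algebra of \cite{OS}, and $t$ may be chosen freely. We put
$$a=k_1u_1,\quad b=-k_1/u_1,\quad c=q^{1/2}k_0u_0,\quad d=-q^{1/2}k_0/u_0 .$$

\subsection{The polynomial representation}
Let $\Gamma$ be the infinite dihedral group generated by $\sigma_0,\sigma_1$. It acts on $\CC^*$ by $\sigma_0y=q/y$, $\sigma_1y=1/y$, and on $\mathbb R$ by $\sigma_0p=1-p$, $\sigma_1p=-p$. The affine Weyl group is $\mathbf W=\Gamma\wr S_n$. Its generators are $s_0=\sigma_0$ in the first coordinate, the transpositions $s_1,\dots,s_{n-1}$, and $s_n=\sigma_1$ in the last coordinate.

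By the PBW theorem of \cite{Sa}, the polynomial representation identifies $H$ with the subalgebra of $\CC(X)\rtimes\mathbf W$ generated by the $X_j^{\pm1}$ and the operators $C_i(s_i-1)$, where
\begin{gather*}
C_0=\frac{(1-c/X_1)(1-d/X_1)}{1-q/X_1^2},\qquad
C_n=\frac{(1-aX_n)(1-bX_n)}{1-X_n^2},\\
C_i=\frac{1-tX_i/X_{i+1}}{1-X_i/X_{i+1}}\qquad(0<i<n).
\end{gather*}
We also use Sahi's duality \cite{Sa}: $H$ is anti-isomorphic to the algebra in which $k_0$ and $u_1$ are interchanged.

\section{Enumeration of the finite dimensional representations}

\subsection{The root system $D_4^{(1)}$}
The real roots are $\alpha+m\delta$, where $\alpha=\pm\epsilon_i\pm\epsilon_j$, $1\le i<j\le4$, $m\in\ZZ$ \cite{K}. Put $(\xi_1,\dots,\xi_4)=(a,b,c,d)$ and $\xi^\alpha=\xi_i^{\pm1}\xi_j^{\pm1}$. We call $\alpha+m\delta$ \emph{resonant} if $\xi^\alpha\in t^mq^{\ZZ}$.

Attach to $k_1,u_1,k_0,u_0$ the roots $\epsilon_1+\epsilon_2$, $\epsilon_1-\epsilon_2$, $\epsilon_3+\epsilon_4$, $\epsilon_3-\epsilon_4$ respectively. If $\alpha$ is attached to $\kappa$, we call $\pm\alpha+m\delta$ \emph{degenerate} when $m\ge0$ and $(-\kappa^2)^{\pm1}=t^m$. Degenerate roots are resonant.

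Let $\mathfrak a$ be the subalgebra of $\widehat{\mathfrak{so}}_8$ generated by the resonant root vectors. The extremal vectors of the basic representation are those of weight $\Lambda_0+\nu-\frac12(\nu,\nu)\delta$, with $\nu$ in the root lattice of $D_4$. Let $\MM$ be the $\mathfrak a$-submodule that they generate.

\subsection{Blocks}
The $X$-weights of a finite dimensional irreducible representation lie in one orbit $\mathbf Wx\subset(\CC^*)^n$. We call such an orbit a \emph{block}. Put $\cE=\CC^*/q^{\ZZ}$. A block is determined by the function
$$\beta_s=\#\{j:x_j\in s\}+\#\{j:x_j^{-1}\in s\},\qquad s\in\cE .$$
Define $\omega_s$ in the same way from $(a,b,c,d)$, and put
$$h_s=\omega_s+\beta_{ts}+\beta_{s/t}-2\beta_s .$$
A coset $\Omega$ of $t^{\ZZ}$ in $\cE$ is \emph{lonely} if it is finite, $\Omega=\Omega^{-1}$, and $\xi_i\in\Omega$ for exactly one index $i$. The block $\beta$ is \emph{admissible} if $h_s\ge0$ for all $s$ and $\beta$ vanishes on all lonely cosets.

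\subsection{Singular vectors}\label{singular}
Let $\mathfrak g$ be the Kac--Moody algebra, with generators $e_y,f_y$, of the graph whose vertices are the $y\in\CC^*$ and whose edges join $y$ to $ty$. The group $\Gamma$ acts on $\mathfrak g$ by $\sigma_ie_y=-e_{\sigma_iy}$, $\sigma_if_y=-f_{\sigma_iy}$. Let $\mathfrak g_i$ be the fixed subalgebra of $\sigma_i$. Let $\LL(y)$ be the fundamental integrable module at the vertex $y$; if $t$ is not a root of unity, it is the Fock space with a basis of partitions. Put
$$\LL_0=\LL(d)\otimes\LL(c),\qquad \LL_1=\LL(b)\otimes\LL(a),\qquad\LL=\LL_0\otimes\LL_1,$$
and let $\hv_i\in\LL_i$ be the highest vector. We grade $\LL$ by blocks, placing $f_{y_1}\cdots f_{y_n}$ in the block of $(y_1,\dots,y_n)$.

Let $y,y'$ be the two fixed points of $\sigma_i$ in $\CC^*$, and let $m,m'$ be their multiplicities among the two parameters of $\LL_i$. Let $\VV_i^\circ$ be the span of
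$$\hv_i,\quad f_y^m\hv_i,\quad f_{y'}^{m'}\hv_i,\quad f_y^mf_{y'}^{m'}\hv_i .$$
Put $\VV_i=U(\mathfrak g_i)\VV_i^\circ$ and $\VV=\VV_0\otimes\VV_1$.

A vector of $\LL$ is \emph{singular} if it is killed by $\sum_{\gamma\in\Gamma}\gamma(e)$ for every $e\in\mathfrak n^+$. These sums are finite on each vector. They preserve $\VV$ and its orthogonal complement $\VV^\perp$ for the contravariant form. By unitarity $\LL=\VV\oplus\VV^\perp$.

\subsection{The main theorems}

\begin{thm}\label{main}
Suppose that $q$ is not a root of unity and $t\ne\pm1$.
\begin{itemize}
\item A block that is not admissible contains no nonzero finite dimensional representation.
\item If $\beta$ is admissible, the complexified Grothendieck group of its finite dimensional representations is isomorphic to the space $\VV_\beta^{\sing}$ of singular vectors in $\VV_\beta$. In particular, $\beta$ contains exactly $\dim\VV_\beta^{\sing}$ finite dimensional irreducible representations.
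\end{itemize}
\end{thm}

\begin{proof}
We use the results of Sections 4--7. The first statement is Proposition~\ref{necessary}. Let $\beta$ be admissible.

By Lemma~\ref{model}, the finite dimensional representations in $\beta$ are the bounded modules over a graded category $\cC$. It is a full subcategory of a category $\tC$. By Lemma~\ref{trunc}, restriction maps the span of the bounded simple $\tC$-modules onto the Grothendieck group in question.

By Lemma~\ref{inj} and Proposition~\ref{chars}, the virtual $\tC$-modules with finitely supported character form a space isomorphic to $\LL_\beta^{\sing}$. If $\LL_\beta=0$, we are done. Otherwise Lemmas~\ref{inj} and~\ref{good} allow us to apply Proposition~\ref{far}, so these virtual modules are exactly the combinations of bounded simple ones. By Proposition~\ref{kernel}, the kernel of restriction is $\LL_\beta^{\sing}\cap\VV^\perp$. The quotient is $\VV_\beta^{\sing}$.
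\end{proof}

The next two statements are proved in Section~\ref{fermions}.

\begin{thm}\label{total}
Suppose that neither $q$ nor $t$ is a root of unity. The number of finite dimensional irreducible representations of $H_n$ is the dimension of the space of vectors of weight $\Lambda_0-n\delta$ in $\MM$ that are killed by all degenerate root vectors.
\end{thm}

\begin{cor}
Suppose that $q,t$ are multiplicatively independent and there are no degenerate roots. Let $\Phi$ be the system of roots $\alpha$ of $D_4$ such that $\xi^\alpha\in t^{m_\alpha}q^{\ZZ}$ for some $m_\alpha\in\ZZ$. Define a weight $\mu$ of $\Phi$ by $(\mu,\alpha)=m_\alpha$. Then the number of finite dimensional irreducible representations of $H_n$ is
$$\sum_{(\lambda,\lambda)-(\mu,\mu)=2n}\dim V_\Phi(\lambda)_\mu ,$$
where $V_\Phi(\lambda)$ runs over the finite dimensional irreducible representations of the semisimple Lie algebra with root system $\Phi$.
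\end{cor}

For $n=1$ and generic $t$, Theorem~\ref{total} gives the rank of $\Phi$ minus the number of $\kappa\in\{k_0,k_1,u_0,u_1\}$ with $\kappa^2=-1$. For $(a,b,c,d)=(q,q^2,q^4,q^8)$ and generic $t$, the numbers for $n=1,2,3$ are $4,9,14$.

\section{A graded model of a block}

\subsection{The category attached to a representation}
Let $G$ be a connected reductive group. Its Weyl group $W$ acts orthogonally on the real Cartan space $\EE$. Let $V=\bigoplus V_j$ be a representation of $G$, and fix a real constant for each $V_j$. Adding this constant to the weights of $V_j$ gives a multiset of affine functions on $\EE$, which we call \emph{matter functions}. We assume that none of them is identically zero, and write $\bar\eta$ for the linear part of $\eta$. The zero sets of the roots and of the matter functions are the \emph{walls}. They cut $\EE$ into \emph{chambers}.

Let $R$ be the ring of complex polynomials on $\EE$, with linear functions in degree $2$. Define a graded category $\cC$ whose objects are the points of $\EE$ off the walls. Its morphisms lie in $\operatorname{Frac}(R)\rtimes W$. They are generated by $R$, by $w\colon p\to wp$, and by
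$$\psi=\prod_{\eta(p)<0<\eta(p')}\bar\eta\ \cdot\prod_{\alpha(p)<0<\alpha(p')}\alpha^{-1}(1-s_\alpha)\ \colon\ p\to p',$$
where $p,p'$ are separated by at most one wall, $\eta$ runs over matter functions and $\alpha$ over roots. A generic path gives a product of such operators, also written $\psi$. Its degree is the number of sign changes of matter functions along the path minus the number of sign changes of roots. A path is \emph{taut} if it crosses no wall twice. The \emph{support} of a morphism is the set of elements of $W$ that occur in it.

A \emph{module} is a linear functor from $\cC$ to finite dimensional vector spaces on which the linear functions act nilpotently. It is \emph{bounded} if it vanishes on all unbounded chambers. We use two known facts; see \cite[\S2]{W}, and also \cite{Sau} and \cite[\S8.6]{CG}.

\begin{itemize}
\item[(B)] For each $w\in W$ choose a taut path from $wp$ to $p'$. The morphisms $\psi w$ form a basis of $\cC(p,p')$ over $R$, on either side. The support of $\psi w$ consists of $w$ and of elements smaller than $w$. Here the Bruhat order is generated by $s_\alpha g<g$ whenever $\alpha$ separates $gp$ from $p'$.
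\item[(P)] Let $B_p\subset G$ and $V_p\subset V$ be the Borel subgroup and the subspace given by the roots and the matter functions positive at $p$. Let $\mathcal L_p$ be the direct image of the constant perverse sheaf under $G\times_{B_p}V_p\to V$. Then $\cC(p,p')=\operatorname{Ext}^*_G(\mathcal L_p,\mathcal L_{p'})$. By the decomposition theorem, the simple modules correspond to the simple perverse summands of the $\mathcal L_p$. Each simple module $L$ has a \emph{balanced} grading, in which the graded dimension of every $L(p)$ is symmetric about $0$. Homomorphisms between the projective covers of balanced simple modules have degree $\ge0$.
\end{itemize}

Let $K(\cC)$ be the complexified Grothendieck group. We identify $\tau\in K(\cC)$ with its trace on endomorphisms. This trace vanishes on homogeneous elements of nonzero degree. The \emph{character} of $\tau$ is the function $\ch\tau(p)=\tau(1_p)$.

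For a point $z\in\EE$, keep only the roots and matter functions that vanish at $z$. This gives a category $\cC_z$ of the same kind, with Weyl group $W_z$. It embeds in $\cC$ by $p\mapsto p_z=z+\varepsilon(p-z)$, with $\varepsilon>0$ small. For a vector $u\ne0$, keep only those whose linear part vanishes at $u$. This gives $\cC^u$, with Weyl group $W^u$, embedded by $p\mapsto p^u=p+u/\varepsilon$. A taut path from a point near $z$ to $p$ can be routed through $p_z$. So by (B) the left adjoint of restriction to $\cC_z$ satisfies
\begin{equation}\label{ind}
(\Ind M)(p)=\bigoplus_{w\in W_z\backslash W}M(wp).
\end{equation}
The summand $M(wp)$ is shifted by the degree of a taut path from $(wp)_z$ to $wp$. The same formula holds for $\cC^u$. Finally, put
$$\Delta(u)=\#\{\eta:\bar\eta(u)\ne0\}-\#\{\alpha:\alpha(u)\ne0\}.$$

\subsection{The category of a block}
Fix $x\in(\CC^*)^n$. Let $W$ be its stabilizer in $\mathbf W$, which is finite, and let $\EE=\mathbb R^n$ with origin at a $W$-fixed point. In the standard coordinates $p_i$ of $\mathbb R^n$, the roots are the following functions, with $k\in\ZZ$:
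$$\pm p_i\pm p_j+k\ \text{ if }\ q^kx_i^{\pm1}x_j^{\pm1}=1,\qquad \pm2p_i+k\ \text{ if }\ q^kx_i^{\pm2}=1 .$$
The matter functions are
$$\pm p_i\pm p_j+k\ \text{ if }\ tq^kx_i^{\pm1}x_j^{\pm1}=1,\qquad \pm p_i+k+\varpi_\xi\ \text{ if }\ \xi q^kx_i^{\pm1}=1 .$$
Here $\xi$ runs over $a,b,c,d$, and $\varpi_a=\varpi_b=0$, $\varpi_c=\varpi_d=\frac12$. Thus $G$ is a product of general linear and symplectic groups, and $V$ is built from eigenspaces in $\Lambda^2\CC^{2n}$ and in four copies of $\CC^{2n}$. If $t\in q^{\ZZ}$, then $V$ also has zero weights. Their matter functions are nonzero constants, since $t\neq1$. From now on, unless we say otherwise, $\cC$ is this category. Let $A$ be the alcove $\frac12>p_1>\dots>p_n>0$.

\begin{lem}\label{model}
The finite dimensional $H$-modules in the block of $x$ are equivalent to the bounded $\cC$-modules. For $p\in wA$, the space $M(p)$ is the generalized weight space of weight $w^{-1}x$.
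\end{lem}

\begin{proof}
This is Lusztig's reduction \cite{L}; compare \cite{Liu}. On the generalized weight space of weight $x'$, write $X_j=x'_j\exp\zeta_j$, where the $\zeta_j$ are the linear coordinates in $R$. The completion of $H$ along the orbit is generated by power series and by the components of the operators $C_i(s_i-1)$.

If $s_ix'\ne x'$, the denominator of $C_i$ is invertible at $x'$, and the only new component is $C_is_i$. If $s_ix'=x'$, the denominator is a unit times a root. In both cases the numerator is a unit times the product of the $\bar\eta$, over the matter functions of $x'$ that vanish on the $i$-th wall of $A$ and are positive on $A$. So the generators agree with the operators $\psi s_i$ up to invertible power series, and the two completed categories coincide. A chamber is bounded exactly when it contains finitely many alcoves.
\end{proof}

Now perturb the constants slightly, so that
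$$0<\varpi_a<\varpi_b<\varpi_c<\varpi_d<\tfrac12,$$
and call the resulting category $\tC$. By (P), $\cC$ is equivalent to the full subcategory of $\tC$ on the points where no matter function has changed sign.

Given a generic point $p$, move the pair $(p,x)$ by $\mathbf W$ so that $p\in A$. Put a letter $f_{x_j}$ at the position $p_j$, and a letter $\boldsymbol\xi$ at each position $\varpi_\xi$. Reading from $\frac12$ down to $0$ gives a \emph{word}
$$\mathsf w_0\,\mathbf d\,\mathsf w_1\,\mathbf c\,\mathsf w_2\,\mathbf b\,\mathsf w_3\,\mathbf a\,\mathsf w_4,$$
where the $\mathsf w_i$ are words in the $f_y$. Characters of $\tC$ are functions on words. A character has finite support if and only if it vanishes on the unbounded chambers. Every object of $\cC$ is isomorphic to one for which only $\mathsf w_2$ is nonempty.

\begin{lem}\label{trunc}
The bounded simple $\cC$-modules are the nonzero restrictions of the bounded simple $\tC$-modules.
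\end{lem}

\begin{proof}
As for any full subcategory, the simple $\cC$-modules are the nonzero restrictions of the simple $\tC$-modules $L$. If $L$ is bounded, so is its restriction. Conversely, suppose that the restriction is nonzero and bounded. For any $p'$ and $u$, the space $L(p'^{\,u})$ is spanned by the images of the spaces $L(p)$, $p\in\cC$, under taut paths. These paths can be routed through $p^u$, which lies in an unbounded chamber of $\cC$. Hence $L(p'^{\,u})=0$.
\end{proof}

\section{Traces}

Lemma~\ref{reduce} and Proposition~\ref{far} hold for the category of any pair $(G,V)$.

\begin{lem}\label{reduce}
Suppose that $\tau\in K(\cC)$ vanishes on $\cC_z$ whenever $z$ is a generic point of the fixed space $\EE^w$ of some $w\in W$. Then $\tau=0$.
\end{lem}

\begin{proof}
Let $\ell_p(w)$ be the number of root hyperplanes separating $wp$ from $p$. If $\tau\ne0$, choose $p$, $w$ and $r\in R$ with $\tau(r\psi w)\neq0$ and with $\ell=\ell_p(w)$ minimal. We take $p$ in general position and $\psi$ along the segment from $wp$ to $p$.

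Factor $r\psi w$ through $p'=(2p+wp)/3$ and exchange the two factors. The result is an endomorphism of $p'$ with nonzero trace. It involves $\ell$ crossings of root hyperplanes. So $\ell_{p'}(w)\le\ell$, and every other element $g$ of its support has $\ell_{p'}(g)<\ell$. By (B) and minimality, we may replace $p$ by $p'$. Under iteration $p$ tends to its projection $z$ to $\EE^w$, and eventually the morphism lies in $\cC_z$. This is a contradiction.
\end{proof}

Let $\cA_k$ be the category of $G=Sp_{2k}$, $V=(\CC^{2k})^{\oplus m}$, with all constants zero.

\begin{lem}\label{inj}
Let $\cC$ be the category of a block and $z$ a generic point of $\EE^w$. No matter function of $\tC$ vanishes at $z$. The category $\cC_z$ is the tensor product of a category without matter and of categories $\cA_k$, one for each fixed point of $\sigma_0$ or $\sigma_1$, with $m$ as in Section~\ref{singular}. The map $\ch$ is injective on $K(\tC)$ and on every $K(\tC^u)$.
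\end{lem}

\begin{proof}
View the pairs $(z_j,x_j)$ as points of $(\mathbb R\times\CC^*)/\Gamma$. The indices in one cycle of $w\in\Gamma\wr S_n$ give the same point. If the product of the entries of $w$ along the cycle is trivial, the position of this point is generic and independent of the other cycles. Otherwise the product is a reflection, and the point is one of $(0,\pm1)$, $(\frac12,\pm q^{1/2})$.

Since $t\ne\pm1$, no matter function involving $t$ vanishes at $z$. The other matter functions vanish only if one of these four points equals $(\varpi_\xi,\xi)$, which does not happen for $\tC$. A category without matter is a nil-Hecke category and has a single simple module. So the last statement follows from Lemma~\ref{reduce}.
\end{proof}

\begin{prop}\label{far}
Suppose that $\Delta(u)>0$ for all $u\ne0$. If $\tau\in K(\cC)$ vanishes on every $\cC^u$, then $\tau$ is a linear combination of bounded simple modules.
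\end{prop}

\begin{proof}
It suffices to show that $\tau$ kills all endomorphisms of objects $p$ in unbounded chambers. Indeed, the nonzero spaces $L(p)$, for $L$ simple, are pairwise nonisomorphic simple $\cC(p,p)$-modules, so their traces are linearly independent.

Say that $p$ \emph{lies at} a unit vector $u$ if $p^u$ is in the same chamber as $p$. If $p,p'$ lie at $u,u'$, the \emph{angle} of a morphism $p\to p'$ is the maximum of $\angle(gu,u')$ over its support. Angles are subadditive under composition. If $g<w$ in the order of (B), then $\angle(gu,u')\le\angle(wu,u')$, and equality forces $g\in W^{u'}wW^u$. Hence a morphism of angle $\le\theta$ is an $R$-combination of basis elements of angle $\le\theta$.

Suppose that the claim fails. Among all $p$, $u$ and endomorphisms of $p$ with nonzero trace, choose one with the smallest angle $\theta$. The minimum exists because there are finitely many chambers and the sphere is compact. We may assume that the endomorphism is $r\psi w$, with $\angle(wu,u)=\theta$. We have $\theta>0$, since $\tau$ vanishes on $\cC^u$.

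\emph{Step 1.} We reduce to the case where $u$ is a generic point of a $w$-stable subspace $\Pi$, which is either a line (and $\theta=\pi$) or a plane rotated by $w$ through $\theta$. Generic means that every root or $\bar\eta$ vanishing at $u$ vanishes on $\Pi$.

If $\theta=\pi$, take $\Pi=\mathbb Ru$. Otherwise let $\Pi$ be the plane spanned by $u$ and $wu$, and let $u'$ be a generic point of the arc between them. Then $W^{u'}$ fixes $\Pi$ pointwise. Take $p$ far out in the direction $u$, and take $\psi$ straight. Factor $r\psi w$ through a point $p'$ lying at $u'$, and exchange the factors. Their angles add up to $\theta$. So the new endomorphism has angle $\le\theta$, and the elements of its support with angle $\theta$ lie in
$$W^{u'}wW^uW^{u'}=wW^u .$$
By minimality, some basis element $r'\psi'w'\in\cC(p',p')$ has nonzero trace, with $w'\in wW^u$ and $\angle(w'u',u')=\theta$. Since $w'u=wu$, we get
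$$\angle(w'u',u')=\theta=\angle(w'u',w'u)+\angle(wu,u').$$
Therefore $w'u'$ lies on the great circle of $\Pi$. So $w'$ preserves $\Pi$ and rotates it through $\theta$. Replace $(p,u,w)$ by $(p',u',w')$.

\emph{Step 2.} Now $\cC^u$ and $\cC^{wu}$ are defined by the same data, so $B\mapsto{}^wB=wBw^{-1}$ is a graded automorphism of $\cC^u$. For an object $p$ of $\cC^u$, let
$$\Theta_p=\psi w\colon p^u\to(wp)^u,$$
where $\psi$ is the straight path from $(wp)^{wu}$ to $(wp)^u$. This path crosses only walls that are not parallel to $\Pi$. So $w$ is the shortest element of $W^uw$, and
$$\Theta_p=\Xi w+(\text{terms of angle}<\theta).$$
Here $\Xi=\prod\bar\eta/\prod\alpha$, the products being over the functions that are negative at $wu$ and positive at $u$. The function $\Xi$ is $W^u$-invariant and independent of $p$. Hence $\Theta_{p'}B-{}^wB\,\Theta_p$ has angle $<\theta$ for every $B\in\cC^u(p,p')$.

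Put $\tau'(B)=\tau(B\Theta_p)$ for $B\in\cC^u(wp,p)$. By the minimality of $\theta$,
\begin{equation}\label{twisted}
\tau'(B_2B_1)=\tau'(B_1\,{}^wB_2).
\end{equation}
The basis elements indexed by $W^uw$ can be chosen in the form $B\Theta_p$, so $\tau'\neq0$.

The degree of $\Theta_p$ is $\frac\theta\pi\Delta(u)$. This is clear for a line. For a plane, the translates of the arc from $wu$ to $u$ under the powers of $w$ cover the circle evenly, each translate sees the same number of sign changes, and a nonzero linear function on $\Pi$ changes sign twice on the circle. Thus $\tau'$ is nonzero on an element $B\in\cC^u(wp,p)$ of negative degree.

Decompose $p$ into shifts of indecomposable projectives $P_j$ with balanced heads. By \eqref{twisted}, $\tau'(B)$ is a sum of values of $\tau'$ on homomorphisms ${}^wP_j\to P_j$ of the same degree as $B$. The head of ${}^wP_j$ is again balanced, so these homomorphisms vanish by (P). This is a contradiction.
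\end{proof}

\section{Characters}

\subsection{Local conditions}
In the next lemma $\cC$ is again arbitrary. Refine its walls to a locally finite $W$-invariant arrangement all of whose chambers are bounded.

\begin{lem}\label{glue}
Let $F$ be a finitely supported $W$-invariant function on the refined chambers. Suppose that for every $z\in\EE$ the function $p\mapsto F(p_z)$ is the character of some $\tau_z\in K(\cC_z)$. Then $F$ is the character of an element of $K(\cC)$.
\end{lem}

\begin{proof}
Choose a point $z$ in each face, equivariantly, and write $|z|$ for the dimension of the face. Consider the finite sum $\sum(-1)^{|z|}\Ind\tau_z$ over the $W$-orbits of faces on which the local function is nonzero. By \eqref{ind}, its character at $p$ is $\sum(-1)^{|z|}F(p_z)$, summed over all faces. This equals $F(p)$ by the Brianchon--Gram formula, which writes the indicator function of a polytope as the alternating sum of the indicator functions of its tangent cones.
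\end{proof}

Let $\mathfrak n\subset\mathfrak g$ be generated by the $f_y$, and put $U=U(\mathfrak n)$ and $\mathfrak k_i=\mathfrak n\cap\mathfrak g_i$. Let $N$ be the pro-unipotent group whose Lie algebra is the product of the root spaces of $\mathfrak n$. Then $\CC[N]$ is the space of finitely supported functionals on $U$. Let $K_i\subset N$ be the fixed subgroup of $\sigma_i$.

A point $z$ groups the letters of a word according to their positions in $[0,\frac12]$. The category $\tC_z$ is the tensor product of one factor for each position.

\begin{lem}\label{local}
The characters of such a factor span the following space.
\begin{itemize}
\item[(i)] At an interior position, the functions on words that satisfy the Serre relations. At $\varpi_\xi$ these include $[f_y,\boldsymbol\xi]=0$ for $y\ne\xi$, and $[f_\xi,[f_\xi,\boldsymbol\xi]]=0$.
\item[(ii)] At $0$, the functionals on $U/U\mathfrak k_1$, and at $\frac12$, the functionals on $U/\mathfrak k_0U$, of the appropriate degree.
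\end{itemize}
\end{lem}

\begin{proof}
In (i) the factor is a quiver Hecke algebra of a simply laced quiver. At $\varpi_\xi$ the quiver has one extra vertex $\boldsymbol\xi$ joined to $\xi$, and we omit a central polynomial variable. The statement is the theorem of \cite{KL,VV2} that the Grothendieck group of projective modules is the enveloping algebra of the nilpotent part, with words corresponding to monomials.

For (ii), consider the position $0$; the other case is the same. Induce a virtual module with character $F\in\CC[N]$ from the direction $u=(1,\dots,1)$. By \eqref{ind}, the result has character $g\mapsto F(g\sigma_1(g)^{-1})$. Every right $K_1$-invariant polynomial $F'$ has this form: take $F(g)=F'(g^{1/2})$, and use that each $g$ is the product of $(g\sigma_1(g)^{-1})^{1/2}$ and an element of $K_1$. So every functional on $U/U\mathfrak k_1$ is a virtual character.

Conversely, we must show that characters kill $U\mathfrak k_1$. The involution $\sigma_1$ either exchanges two components of the graph or reverses one. In the second case its fixed algebra is $\mathfrak{so}_\infty$ or a possibly twisted affine orthogonal algebra. Listing the simple roots, we see that $\mathfrak k_1$ is generated by elements whose degrees, modulo $\sigma_1$, are the multisets
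$$\{y\}\ \ (y^2\ne1),\qquad \{y,ty\}\ \ (y^2=1),\qquad \{1,t,-1\}\ \ (\text{only if }t^2=-1).$$
By restriction to local categories, it is enough to treat these three degrees. By the PBW theorem, $U/U\mathfrak k_1$ has dimension $1$, $2$, $4$ in them. The corresponding pairs $(G,V)$ are
$$(GL_1,0),\qquad(SL_2\times GL_1,\CC^2),\qquad(SL_2\times GL_1\times SL_2,\CC^2\oplus\CC^2).$$
They have $1$, $2$, $4$ orbits, all with connected stabilizers. By (P) there are at most that many simple modules, so there are no further characters.
\end{proof}

\subsection{Finitely supported characters}

\begin{prop}\label{chars}
The finitely supported virtual characters of $\tC$ form a space isomorphic to $\LL_\beta^{\sing}$.
\end{prop}

\begin{proof}
By Lemmas~\ref{glue} and~\ref{local}, they are the finitely supported functions on words that kill the Serre relations, the left multiples by $\mathfrak k_0$ and the right multiples by $\mathfrak k_1$.

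The Serre relations involving $\boldsymbol\xi$ are the defining relations of the $U$-module $\LL(\xi)$, realized as $\operatorname{ad}(U)\boldsymbol\xi$. Commuting all letters $f_y$ to the middle, we identify the span of the words modulo the Serre relations with $\LL_0\otimes U\otimes\LL_1$. A finitely supported functional on this space is a polynomial map $F$ from $N$ to the graded dual of $\LL$. The remaining conditions say that
$$F(g_0gg_1)(g_0\ell_0\otimes g_1^{-1}\ell_1)=F(g)(\ell_0\otimes\ell_1)\qquad(g_i\in K_i,\ \ell_i\in\LL_i).$$
In particular $\varphi=F(1)$ is invariant under $K_0\cap K_1$. Under the contravariant form, such functionals are the singular vectors.

We claim that $N=K_0K_1$, with factors that can be chosen to depend polynomially on the element. Since $q$ is not a root of unity, every $\Gamma$-orbit of roots is a chain, infinite in one or both directions, whose consecutive terms are related alternately by $\sigma_0$ and $\sigma_1$. Moving along the chain, we can solve $\nu=\nu_0+\nu_1$ with $\sigma_i\nu_i=\nu_i$ for any $\nu\in\operatorname{Lie}N$, so that each component of $\nu_i$ depends on finitely many components of $\nu$. Induction on the height proves the claim.

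Consequently $F$ is recovered from $\varphi$ by
\begin{equation}\label{formula}
F(g_0g_1)(\ell_0\otimes\ell_1)=\varphi(g_0^{-1}\ell_0\otimes g_1\ell_1).
\end{equation}
For any invariant $\varphi$, this formula defines a polynomial map with the required property. The correspondence respects the grading by blocks.
\end{proof}

Taking $\ell_i=\hv_i$ in \eqref{formula} gives the $X$-character of the virtual $H$-module attached to $\varphi$.

\subsection{Restriction to $\cC$}
Characters need not separate the simple $\cC$-modules, because of the factors $\cA_k$ in Lemma~\ref{inj}. Fix a point $y$ with $\sigma_1y=y$, of multiplicity $m\le2$, and put $f=f_y$, $\hv=\hv_1$. Let $\tA_k\supset\cA_k$ be the category with perturbed constants. Modulo the Serre relations, its words span the degree $k$ part $Z_k$ of $\CC[f]\otimes(\CC^2)^{\otimes m}\subset U\otimes\LL_1$. Let $Z'_k$ be the span of $f^k\otimes\hv$ and, if $k\ge m$, of $f^{k-m}\otimes f^m\hv$.

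\begin{lem}\label{rgroup}
An element of $K(\tA_k)$ restricts to zero on $\cA_k$ if and only if its character kills $Z'_k$.
\end{lem}

\begin{proof}
For $m=0$ there is only one simple module. Let $m>0$. As in Lemma~\ref{inj}, $\ch$ is injective on $K(\tA_k)$, so $Z_k$ maps onto the dual space. Let $\mathcal P_k$ be the span in this dual of the projective $\cA_k$-modules, and let $\mathcal P'_k$ be the image of $Z'_k$. We must show that $\mathcal P_k=\mathcal P'_k$. We have $f^k\otimes\hv\in\mathcal P_k$, and $f\mathcal P_k\subset\mathcal P_{k+1}$ by induction of projectives. So it suffices to prove that $\mathcal P_k\subset\mathcal P'_k$ and that $\cA_m$ has at least two simple modules.

If $m=1$, then $Z'_k=Z_k$, and $\cA_1$ is given by the algebra $R\rtimes\ZZ/2$, which has two simple modules.

Let $m=2$. The category $\tA_1$ has $\Delta=2$. By Lemma~\ref{glue} and Proposition~\ref{far}, each functional on $Z_1$ that kills $f\otimes\hv$ is the character of a combination of bounded modules. Induce these, together with the simple nil-Hecke module of $GL_{k-1}$, from the direction $(1,\dots,1,0)$. The induced modules vanish on $\cA_k$. By \eqref{ind}, the value of an induced character on a word is, up to a constant, the sum of the values of the original one on the $k$ subwords with a single letter $f$. So these characters span the annihilator of $Z'_k$, and $\mathcal P_k\subset\mathcal P'_k$.

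Finally, consider the variety of triples consisting of a Lagrangian plane in $\CC^4$ and two vectors in it. It is a resolution of the $7$-dimensional variety of orthogonal pairs of vectors. The resolution is semismall, and its fibre over the $5$-dimensional locus of pairs of rank one is $\mathbb P^1$. So the direct image has two nonisomorphic summands, and (P) gives two simple $\cA_2$-modules.
\end{proof}

\begin{prop}\label{kernel}
Let $\tau\in K(\tC)$ correspond to $\varphi\in\LL_\beta^{\sing}$. Then $\tau$ restricts to zero on $\cC$ if and only if $\varphi\in\VV^\perp$.
\end{prop}

\begin{proof}
Apply Lemmas~\ref{reduce} and~\ref{inj}, and then Lemma~\ref{rgroup} at each of the four fixed points. They show that the restriction vanishes if and only if $\ch\tau$ kills $\VV_0^\circ\otimes U\otimes\VV_1^\circ$. By \eqref{formula}, this means that $\varphi$ is orthogonal to $U(\mathfrak k_0)\VV_0^\circ\otimes U(\mathfrak k_1)\VV_1^\circ$.

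The two fixed points of $\sigma_i$ are not adjacent, and $\sigma_ie_y=-e_y$ at each of them. So $\VV_i^\circ$ is spanned by weight vectors killed by $\mathfrak g_i\cap\mathfrak n^+$. Hence $U(\mathfrak k_i)\VV_i^\circ=\VV_i$.
\end{proof}

\section{Admissible blocks}

\begin{lem}\label{good}
If $\beta$ is admissible and $\LL_\beta\ne0$, then $\Delta(u)>0$ for all $u\ne0$.
\end{lem}

\begin{proof}
For a finitely supported function $\gamma$ on $\cE$, put
$$Q(\gamma)=\tfrac12\sum_s(\gamma_s-\gamma_{ts})^2,\qquad\rho(\gamma)=\sum_{s^2=1}\gamma_s+\sum_{s^2=t}\gamma_s .$$
Counting weights gives $2(\dim V-\dim G)=\sum\omega_s\beta_s-Q(\beta)-\rho(\beta)$.

The positive eigenspaces of $u$ on $\CC^{2n}$ have dimension vectors $\gamma^1,\dots,\gamma^l$, which are functions on $\cE$. Put $\gamma_s=\sum_j(\gamma^j_s+\gamma^j_{1/s})$. The fixed parts of $V$ and $G$ are those of the block $\beta-\gamma$, together with quiver representations that contribute $-Q(\gamma^j)$ to $\dim V-\dim G$. Subtracting, we get
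$$2\Delta(u)=\sum_s\gamma_sh_s+Q(\gamma)-\rho(\gamma)+2\sum_jQ(\gamma^j).$$

Consider the contribution of a coset $\Omega$ of $t^{\ZZ}$ to the first three terms. Let $k$ be the minimum of $\gamma$ on $\Omega$; it is zero if $\Omega$ is infinite. If $\Omega$ is finite, then $\sum_\Omega\gamma_sh_s\ge k\sum_\Omega h_s=k\sum_\Omega\omega_s$. If $k>0$, then $\sum_\Omega\omega_s>0$, because $\LL_\beta\ne0$.

If $\Omega\neq\Omega^{-1}$, then $\rho$ contributes nothing. If $\Omega=\Omega^{-1}$, then $\rho$ adds the values of $\gamma$ at the centres of the reflection $s\mapsto s^{-1}$. There is one centre on an infinite coset and there are two on a finite one. Since $Q(\gamma)\ge\frac12\sum|\gamma_s-\gamma_{ts}|$ and $\gamma$ is symmetric, the contribution of $\Omega$ to $Q-\rho$ is at least $-2k$. If $k>0$, then $\Omega$ is not lonely, so $\sum_\Omega\omega_s\ge4$.

Thus every coset contributes a nonnegative amount, which is positive if $k>0$. If $k=0$ for all cosets, then some $\gamma^j$ is not constant along cosets, and $Q(\gamma^j)>0$.
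\end{proof}

\begin{prop}\label{necessary}
A block that contains a nonzero finite dimensional representation is admissible.
\end{prop}

\begin{proof}
Let $L$ be a balanced bounded simple $\cC$-module. We write $\langle k\rangle$ for the shift that raises degrees by $k$.

\emph{The inequalities.} Suppose that $h_s<0$. Append to $x$ a coordinate $x_{n+1}\in s$. Let $\cC'$ be the resulting category, $u$ the new coordinate vector, and $\zeta=\zeta_{n+1}$. Then $\cC'^{\,u}=\cC[\zeta]$. The number $D=\Delta(u)$ equals $h_s$ if $s^2\ne1$, and $h_s-2$ if $s^2=1$. Let $M=\Ind L$, where $\zeta$ acts on $L$ by zero, and write $\Res$ for restriction to $\cC'^{\,u}$.

Since $L$ is bounded, only the elements with $wu=\pm u$ contribute to $M(p^{\pm u})$ in \eqref{ind}. If $s^2\ne1$, we get $\Res M=L$ and $M(p^{-u})=L(p)\langle D\rangle$. If $s^2=1$, then $\Res M$ is an extension of $L\langle D\rangle$ by $L$.

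This extension splits. To see this, induce $L[\lambda]$ instead, with $\zeta$ acting by the variable $\lambda$. In the resulting extension, $\zeta$ acts by $\lambda$ on the submodule and by $-\lambda$ on the quotient. At $\lambda=0$ it gives a homomorphism $L\langle D\rangle\to L$ of degree $2$, which vanishes because $D\ne-2$. So the operator $(\lambda-\zeta)/2\lambda$ is defined, and it is a projector onto a complement of the submodule.

Let $Y$ be a graded simple quotient of $M$. The generating copy of $L$ survives in $\Res Y$. The summand $L\langle D\rangle$ does not. Otherwise adjunction would make $Y$ a quotient of $M\langle D\rangle$, whose restriction has no factor $L$. So $\Res Y=L$, and $Y$ is balanced. By (P), all composition factors of $M$ are balanced modules shifted by some $k\ge0$. Hence every nonzero space $M(p')$ has mean degree $\ge0$. But $M(p^{-u})$ has mean degree $D$ or $D/2$, a contradiction.

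\emph{The lonely cosets.} The category $\cC$ is a tensor product over the sets $\Omega\cup\Omega^{-1}$, and $L$ gives a nonzero bounded module over each factor. Suppose that $\beta$ is nonzero on a lonely coset. Its factor involves only one of $a,b,c,d$, so it does not change if we replace the other three by very general numbers. By Lemma~\ref{model}, the DAHA with the new parameters, in some positive rank, has a nonzero finite dimensional representation. So does its dual.

The dual algebra has parameters
$$(\xi'_1,\dots,\xi_4')=(k_1k_0,\ -k_1/k_0,\ q^{1/2}u_1u_0,\ -q^{1/2}u_1/u_0).$$
Only one of the four numbers $k_1u_1^{\pm1}$, $k_0u_0^{\pm1}$ has been kept fixed. So none of $\xi_i'^2$ and $\xi'_i\xi_j'^{\pm1}$ $(i\ne j)$ lies in $q^{\ZZ}t^{\ZZ}$. The sums $\sum_\gamma\gamma(e)$ therefore act independently on the four factors $\LL(\xi_i')$.

If no nonzero power of $q$ is a power of $t$, they act on each factor through all of $\mathfrak n^+$. Otherwise the factor is a Fock space, and they include all the annihilation operators of its Heisenberg algebra. In both cases the only singular vectors are the multiples of the highest vector. This contradicts Lemma~\ref{trunc} and Proposition~\ref{chars}.
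\end{proof}

\section{Passage to the root system $D_4^{(1)}$}\label{fermions}

In this section $t$ is not a root of unity. Consider fermions $\chi_i(r)$, with $i\in\{\pm1,\dots,\pm4\}$ and $r\in\ZZ+\frac12$, such that
$$[\chi_i(r),\chi_j(r')]_+=\delta_{i,-j}\delta_{r,-r'},\qquad\chi_i(r)^*=\chi_{-i}(-r).$$
Their Fock space has an orthonormal basis of monomials in the $\chi_i(r)$ with $r>0$, and $\chi_i(r)$ raises the energy by $r$. The even part is the basic representation. The normally ordered operator
$$E_{ij}(m)=\sum_r\chi_i(r)\chi_{-j}(m-r)$$
has weight $\epsilon_i-\epsilon_j-m\delta$, where $\epsilon_{-i}=-\epsilon_i$.

A mode $(i,r)$ is \emph{filled} in a monomial if $\chi_i(r)$ kills it. Exactly one of $(i,r)$ and $(-i,-r)$ is filled. For each $i>0$, the filled modes $(i,r)$ form the Maya diagram of a charged partition. The extremal vectors are the monomials with four empty partitions. A removable box is a filled mode $(i,r)$ with $(i,r-1)$ empty, and its \emph{colour} is $\xi_it^{r-1/2}$. Addable boxes are defined with filled and empty exchanged. The subspace of charge zero is $\LL$, with $f_y$ adding boxes of colour $y$, and the weight $\Lambda_0-n\delta$ corresponds to $n$ boxes.

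Put $\xi_{-i}=\xi_i^{-1}$, and call $\xi_it^r\in\cE$ the \emph{site} of $(i,r)$. For $s\in\cE$ and $k>0$, let
$$B_s(k)=\sum_{(i,r)\text{ at the site }s}\chi_i(r)\chi_{-i}(k-r).$$
On $\LL$, the adjoints $B_s(k)^*$ span the operators $\sum_\gamma\gamma(e)$. Indeed, on matrix units indexed by $\CC^*$ the involution $\sigma_i$ sends the unit $(y,y')$ to minus the unit $(\sigma_iy',\sigma_iy)$. The terms with $i>0$ in $B_s(k)$ come from the translations in $\Gamma$, and those with $i<0$ from the reflections.

The operator $E_{ij}(m)$ preserves sites exactly when $\xi_it^m=\xi_j$ in $\cE$. For $j\ne\pm i$ these are the resonant root vectors. They commute with all $B_s(k)$ and $B_s(k)^*$: they do so on the space of modes, and a commutator of nonzero weight has no central term.

Order the modes by $r$, and then by $i$. Call a site-preserving operator $E_{ij}(m)$ \emph{positive} if $m>0$, or if $m=0$ and $i>j$.

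\begin{lem}\label{casimir}
A vector killed by all $B_s(k)^*$ and by the adjoints of all positive $E_{ij}(m)$ is a combination of monomials with the same property. In such a monomial, with colours taken in $\cE$:
\begin{itemize}
\item[(a)] if $(i,r)$ is filled and $(i,r-k)$ is empty, with $k>0$, then $\xi_i^2t^{2r-k}=1$;
\item[(b)] if there is a removable box of colour $s$, then $s^2=1$ and there is no addable box of colour $s$.
\end{itemize}
\end{lem}

\begin{proof}
The vectors in question form the kernel of
$$\mathsf C=\sum_{s,\,k>0}B_s(k)B_s(k)^*+\sum_{\text{positive}}E_{ij}(m)E_{ij}(m)^* .$$
We show that $\mathsf C$ is diagonal on monomials. After normal ordering, its quadratic terms have weight zero, so they are diagonal. Its quartic terms are
$$\mathsf T={:}\chi_i(r)\chi_{-i}(k-r)\chi_j(r'-k)\chi_{-j}(-r'){:}\,,$$
where $(i,r)$ and $(j,r')$ have the same site. The first sum contributes $\mathsf T$ when $k>0$. The second contributes $-\mathsf T$ when $(i,r)>(j,r')$. The substitution $(i,r,j,r',k)\mapsto(j,r'-k,i,r-k,-k)$ fixes $\mathsf T$ and reverses both inequalities. So everything cancels except terms with $k=0$ or $(i,r)=(j,r')$, and these are diagonal.

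The move from $(i,r)$ to $(i,r-k)$ is the same as the move from $(-i,k-r)$ to $(-i,-r)$. The two descriptions enter the operators $B_s(k)^*$ with opposite signs. They cancel for all $s$ only if $(i,r)$ and $(-i,k-r)$ have the same site. This gives (a), and the equality $s^2=1$ in (b).

Similarly, suppose that $(i,r)$ is filled, $(j,r')$ is empty, they have the same site, and $j\ne-i$. Then $(i,r)<(j,r')$. A removable box of colour $s=s^{-1}$ gives two filled modes $(i,r)$, $(-i,1-r)$ at the site $st^{1/2}$. An addable one gives two empty modes $(j,r')$, $(-j,1-r')$ at the same site, and we may assume $j\ne-i$. Then $(i,r)<(j,r')$ and $(-i,1-r)<(-j,1-r')$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{total}]
For a monomial, let $h_s$ be the number of addable minus the number of removable boxes of colour $s$, plus the same number for $s^{-1}$. On $\LL_\beta$ this agrees with the earlier definition. It depends only on the occupation numbers of the sites, so it commutes with $\mathfrak a$. Call a monomial admissible if all $h_s\ge0$ and its $i$-th partition is empty whenever $\xi_i$ lies in a lonely coset. No resonant root involves such an index $i$. So the combinations of even admissible monomials that are killed by all $B_s(k)^*$ form an $\mathfrak a$-module $\mathcal S$. It contains the extremal vectors, hence $\MM$.

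Suppose that $\mathcal S\ne\MM$. In $\mathcal S\cap\MM^\perp$ choose a nonzero vector $\varphi$ of minimal energy that is also killed by the adjoints of the positive root vectors with $m=0$. We check that it is killed by $E_{ii}(m)^*$ when $m>0$ and $t^m=1$ in $\cE$. Let $\Omega$ be the coset of $\xi_i$. If $\xi_j\in\Omega$ and $j\neq\pm i$, then $E_{ii}(m)^*-E_{jj}(m)^*$ lies in $\mathfrak a$ and kills $\varphi$. There are three cases.
\begin{itemize}
\item If $\Omega\ne\Omega^{-1}$, the sum of the $E_{jj}(m)^*$ with $\xi_j\in\Omega$ is $\sum_{s\in\Omega}B_s(m)^*$, which kills $\varphi$.
\item If $\Omega=\Omega^{-1}$ is not lonely, we use both $j$ and $-j$, together with $E_{-j,-j}(m)=-E_{jj}(m)$.
\item If $\Omega$ is lonely, the corresponding partition is empty.
\end{itemize}
So Lemma~\ref{casimir} applies to $\varphi$. By (b), a removable box of colour $s$ would give $h_s<0$. Hence $\varphi$ is a combination of extremal vectors, a contradiction. Therefore the weight space $\Lambda_0-n\delta$ of $\MM$ is the sum of the spaces $\LL_\beta^{\sing}$ over the admissible blocks of rank $n$.

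It remains to show that $\VV\subset\LL$ is the common kernel of the degenerate root vectors. Keep only the indices $\pm1,\pm2$, and take sites in $\CC^*$ instead of $\cE$. Lemma~\ref{casimir} holds with the same proof, and the operators $B_s(k)$ now span the action of $\mathfrak k_1$. The common kernel in $\LL_1$ of the degenerate root vectors is a unitary $\mathfrak g_1$-module. So it is generated by vectors killed by all $B_s(k)^*$, and these are combinations of monomials satisfying (a) and (b).

By (a) with $k=1$, each partition of such a monomial has at most one removable box, so it is a rectangle. By (a) with $k=2$, it has at most one box. By (b), such a box has colour $\pm1$, and it is present in both partitions if $a=b$. So these monomials lie in $\VV_1^\circ$.

Conversely, the degenerate root vectors kill $\VV_1^\circ$. They do not raise the energy, and they produce vectors of nonzero charge, which have energy at least $1$. This settles the vacuum. It also settles a generator of energy $1$, for which $a\ne b^{\pm1}$ and every degenerate root has $m>0$. For a generator of energy $2$, either $a=-b=\pm1$ and there are no degenerate roots, or $a=b=\pm1$ and the generator is the $\mathfrak{so}_4$-invariant product of the four $\chi_i(\frac12)$.

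So the kernel is $\VV_1$. The same argument with $c/q^{1/2}$ and $d/q^{1/2}$ gives $\VV_0$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Here $\mathfrak a$ is semisimple with root system $\Phi$, and $\Lambda_0-n\delta$ restricts to $\mu$. The function $\alpha\mapsto m_\alpha$ extends linearly to $\ZZ\Phi$. An extremal vector can contribute to the weight $\Lambda_0-n\delta$ only if its weight is $\Lambda_0-n\delta+\nu+m_\nu\delta$ with $\nu\in\ZZ\Phi$. Such a weight is extremal exactly when $n=m_\nu+\frac12(\nu,\nu)$. For $\lambda=\mu+\nu$ this reads $(\lambda,\lambda)-(\mu,\mu)=2n$.

The extremal vector generates an irreducible $\mathfrak a$-module with extremal weight $\lambda$. Two of them generate the same module exactly when they are conjugate under the Weyl group of $\Phi$. Theorem~\ref{total} now gives the formula.
\end{proof}

\end{document}
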